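\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\WW}{\mathbb W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\Wick}[1]{\,{:}#1{:}\,}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks

\begin{document}

\title[Sharp large $N$ limit of the $O(N)$ linear sigma model in 3D]{Sharp large $N$ limit of the $O(N)$ linear sigma model in 3D at every mass and coupling}
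\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate at which the three dimensional $O(N)$ linear sigma model approaches the massive Gaussian free field. For every mass $m>0$ and coupling $\lambda>0$, the Wasserstein distance between the law of $k$ components and that of $k$ independent free fields is of exact order $k/N$. The constants do not depend on the size of the torus, and the estimate persists in infinite volume. We also prove that the normalized Wick square of the field converges to a Gaussian field with an explicit covariance. Previously, an upper bound of order $N^{-1/2}$ and tightness of the Wick square were known on a fixed torus, for large mass or weak coupling. The proof combines the variational method of Barashkov and Gubinelli with an explicit approximate minimizer and a measure preserving flow on Wiener space.
\end{abstract}

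\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The $O(N)$ linear sigma model is the $\Phi^4$ theory with $N$ components. On the torus $\T_L^3=(\R/L\mathbb Z)^3$, $L\ge1$, it is the law of $\Phi=(\Phi_1,\dots,\Phi_N)$ given formally by
\begin{equation}\label{formal}
d\nu^N(\Phi)\propto\exp\Big(-\int_{\T_L^3}\frac12|\nabla\Phi|^2+\frac m2|\Phi|^2+\frac\lambda{4N}|\Phi|^4\,dx\Big)\mathcal D\Phi .
\end{equation}
Since the work of Wilson \cite{Wil}, one expects any fixed number of components to become independent free fields as $N\to\infty$. In three dimensions Shen, Zhu and Zhu \cite{SZZ} proved this on a fixed torus, when the mass is large compared with the coupling. They left open \cite[Section 1.4]{SZZ} the remaining values of $(m,\lambda)$, the passage to infinite volume, and the limit of the quadratic $O(N)$-invariant observable. We treat all three questions and find the exact order of the error.

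We give meaning to \eqref{formal} by lattice approximation. Let $\eps\le1$ be such that $L/\eps$ is an odd integer, let $\Lambda=(\eps\mathbb Z/L\mathbb Z)^3$, and write $\int dx=\eps^3\sum_{x\in\Lambda}$. Let $C=(m-\Delta_\eps)^{-1}$, with kernel $C(x)$, and set
\[
a=C(0),\qquad \delta=\frac{2(N+2)\lambda^2}{N^2}\int C(x)^3dx,
\]
\begin{equation}\label{V}
V(\phi)=\int\frac\lambda{4N}\big(|\phi|^2-(N+2)a\big)^2+\frac12\Big(\delta+\frac rN\Big)|\phi|^2\,dx,\qquad
\nu^N_\eps\propto e^{-V}\mathcal N(0,C)^{\otimes N}.
\end{equation}
The number $r$ may depend on $N,L,\eps$, subject to $|r|\le r_0$. It allows for any choice of the finite part of the logarithmic counterterm. We extend lattice fields to $\T_L^3$ by trigonometric interpolation. The measures $\nu_\eps^N$ are then tight as $\eps\to0$ (by Theorem \ref{th:uni}), and \emph{$\nu^N$ denotes any of their limit points}.

The normalization of \cite{SZZ} is obtained by dividing $\Phi$ by $\sqrt2$ and doubling $\lambda$. That paper introduces $\nu^N$ as the invariant measure of the Langevin dynamics, and records its description as a lattice limit in \cite[Remark 4.1]{SZZ}, on the basis of \cite{GH,HM,ZZ}. We take the lattice description as the definition and do not reprove this identification. Nothing about the dynamics is used below.

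\subsection{Main results}
Let $\nu=\mathcal N(0,(m-\Delta)^{-1})$ be the free field on $\T^3_L$, and let $\nu^N_k$ be the law of $(\Phi_1,\dots,\Phi_k)$ under $\nu^N$. We use the Wasserstein distance per unit volume,
\[
\WW_\alpha(\mu,\mu')^2=\inf L^{-3}\,\E\|(4-\Delta)^{\alpha/2}(\phi-\psi)\|_{L^2(\T_L^3;\R^k)}^2,
\]
where the infimum is over couplings $\phi\sim\mu$, $\psi\sim\mu'$. For fixed $L$ and $\alpha=-\frac12-\kappa$, this is equivalent to the distance used in \cite{SZZ}.

\begin{theorem}\label{th:1}
Let $m>0$, $\lambda>0$ and $\alpha<\frac12$. There are $c_1,c_2>0$ and $N_0$, depending only on $m,\lambda,r_0,\alpha$, such that for all $L\ge1$ and $1\le k\le N$,
\[
\WW_\alpha(\nu_k^N,\nu^{\otimes k})\le c_2\frac kN,
\qquad\text{and}\qquad
\WW_\alpha(\nu_k^N,\nu^{\otimes k})\ge c_1\frac kN\quad\text{if }N\ge N_0 .
\]
\end{theorem}

For translation invariant laws on $\mathcal S'(\R^3)^k$, define $\WW_\alpha^2$ as the infimum of $\E\int_{[0,1]^3}|(4-\Delta)^{\alpha/2}(\phi-\psi)|^2$ over translation invariant couplings.

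\begin{corollary}\label{cor}
For fixed $N$, the periodic extensions of $\nu^N$ are tight in $\mathcal S'(\R^3)^N$ as $L\to\infty$. Every limit point satisfies both bounds of Theorem \ref{th:1}, with $\nu$ the free field on $\R^3$.
\end{corollary}

Our second theorem concerns the observable $\cO^N=N^{-1/2}\Wick{|\Phi|^2}$. It is defined in Section \ref{sec:obs} by mollifying $\Phi$ and subtracting the corresponding free field expectation. Let $B$ be the operator of convolution with the square of the Green function of $m-\Delta$.

\begin{theorem}\label{th:2}
Let $m>0$, $\lambda>0$ and $\kappa>0$. For each $L$, as $N\to\infty$, the field $\cO^N$ converges in law in the Besov space $B^{-1-\kappa}_{1,1}(\T^3_L)$ to the centered Gaussian field with covariance $2B(1+\lambda B)^{-1}$. Moreover, for smooth $g$ with $\|(4-\Delta)g\|_{L^1}\le A$,
\begin{equation}\label{clt}
\Big|\E e^{i\la\cO^N,g\ra}-e^{-\la g,B(1+\lambda B)^{-1}g\ra}\Big|\le cN^{-1/4},
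\end{equation}
where $c$ depends only on $m,\lambda,r_0,A$.
\end{theorem}

We now compare these statements with earlier work. Theorems 1.1 and 1.2 of \cite{SZZ} assume $m\ge1+c_0\lambda(1+\lambda^{59})$. They give the bound $C_kN^{-1/2}$ for $\alpha<-\frac12$, and tightness of $\cO^N$, on a fixed torus. To our knowledge these were the best results for the continuum model in three dimensions.

More is known in two dimensions. Kupiainen \cite{Kup} obtained the $1/N$ expansion of the pressure. For large mass, convergence to the free field was proved in \cite{SSZZ}, and the analogue of Theorem \ref{th:2}, with the same covariance formula, in \cite{SZZ2}. Delgadino and Smith \cite{DS} proved convergence at rate $N^{-1/2}$ for all couplings and in infinite volume, and suggested that the true rate for observables should be $N^{-1}$. Their proof bounds the entropy relative to the free field. That route is not available in three dimensions, where the interaction is not a finite random variable under the free field.

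The order $k/N$ is familiar from projections of the uniform law on a sphere \cite{DF}, and from mean field Gibbs measures with finite dimensional particles \cite{Lac,RW}. For the spin $O(N)$ model on a fixed lattice, at and below the critical temperature, Jiang, Hou and Li \cite{JHL} recently proved Wasserstein bounds uniform in the volume, reaching the order $k/N$ in the ordered phase in dimension at least five.

\subsection{Methodology and difficulties}
We represent $\Phi$ as a free field $Z$ plus the integral of the optimal drift in the Bou\'e--Dupuis formula \cite{BD}. The use of this formula for $\Phi^4_3$, with a decomposition into scales and a change of drift that absorbs the singular quadratic term, is due to Barashkov and Gubinelli \cite{BG}. As in \cite{SZZ}, we gain powers of $N^{-1/2}$ by measuring sums over components in Hilbert norms. Three further ideas are needed.

First, we construct a drift which is a critical point of the variational problem up to an error $O(N^{-1/2})$. Its main part produces an explicit field $X$ in the third Wiener chaos.

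Second, the expansion around this drift contains a quadratic term of order one. Estimating it in absolute value would force $\lambda$ to be small. Instead we combine its part below the frequency $N^{1/4}$ with the cubic and quartic terms into a square. The remainder carries a negative power of $N$. This gives
\begin{equation}\label{dec}
\Phi=Z+X+N^{-1/2}\hat Y,
\end{equation}
where the Euclidean norm of $\hat Y$ in $\R^N$ is of order one.

Third, $X$ moves the first $k$ components by $\sqrt{k/N}$, so \eqref{dec} by itself gives only the rate $N^{-1/2}$. We show that this displacement is, up to $O(k/N)$, part of a divergence free vector field on Wiener space. Hence it does not change the law to first order.

\subsection{Background and heuristics}
In the auxiliary field picture \cite{CJP,Kup}, each component is a free field in the random potential $N^{-1/2}\sigma$, where $\sigma\approx\lambda\cO^N$. To first order this potential changes $\cO^N$ by $-B\sigma$. Thus $(1+\lambda B)\sigma\approx\lambda N^{-1/2}\Wick{|Z|^2}$. The operator on the left is invertible for every $\lambda>0$, which suggests that no smallness should be needed. In Section \ref{sec:aux} we solve a version of this equation that is adapted to the scale decomposition.

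\subsection{Future directions}
Our constants depend on $m$. We do not treat the critical and ordered phases in infinite volume, where the limiting mass vanishes. We also do not prove uniqueness of the infinite volume state, or a mass gap at finite $N$.

\subsection{Structure of the paper}
Section \ref{sec:sto} contains the stochastic estimates and the approximate minimizer. Section \ref{sec:uni} proves \eqref{dec}. The main results are deduced in Section \ref{sec:con}. Appendix \ref{app} collects Besov estimates.

\subsection{Some notations}
We work on the lattice unless stated otherwise. Constants in $\lesssim$ depend only on $m,\lambda,r_0$ and on the exponents involved. They never depend on $N,k,L,\eps$ or on the scale parameters. Vectors and tensors carry the Euclidean (Hilbert--Schmidt) norm, and $\la\cdot,\cdot\ra$ is the inner product of $L^2(\Lambda)$. For random fields we write
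\[
(f,g)=L^{-3}\E\la f,g\ra,\qquad \|f\|_p^p=L^{-3}\E\int|f|^p,\qquad \|f\|_{\alpha,p}=\sup_{j\ge0}2^{j\alpha}\|\Delta_jf\|_p,
\]
with the blocks $\Delta_j$ defined below. For a random field, $f=O(A)$ means that $\|f\|_p\lesssim A$ for every $p<\infty$. If $f$ is stationary and lies in a fixed finite sum of Wiener chaoses, then hypercontractivity gives $f=O(\|f\|_2)$. In particular, Fourier multipliers with bounded symbol preserve $O(\cdot)$ bounds on such fields.

\section{Stochastic terms and decomposition of the field}\label{sec:sto}

\subsection{Scales and the variational formula}
Let $\la\xi\ra$ be the symbol of $(4-\Delta_\eps)^{1/2}$. It is comparable to $1+|\xi|$ on the Brillouin zone, and it is subadditive on the dual group. By the size of a frequency $\xi$ we mean $\la\xi\ra$.

Fix a smooth nonincreasing function $\rho$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, such that $\sqrt{-\rho'}$ is smooth. Let $S_t$ be the multiplier $\rho(\la\xi\ra/t)$, so that $S_1=0$. Put
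\[
\Delta_j=S_{2^{j+1}}-S_{2^j},\qquad \theta_t=S_{t/2},\qquad C_t=S_tC,\qquad J_t=\dot C_t^{1/2}.
\]
Then $J_t$ is supported on frequencies in $[t,2t]$, and $\theta_tJ_s=\dot\theta_tJ_s=0$ for $s\ge t$.

For $1\le t\lesssim\eps^{-1}$, integration by parts and periodization show that the kernels of $S_t$, $t\dot S_t$, $t^{3/2}J_t$ and $t^3\dot C_t$ are $\lesssim t^3(1+t|x|)^{-5}$. For larger $t$ we have $S_t=1$, and the other three operators vanish. Hence all four are bounded in every $\|\cdot\|_p$, and
\begin{equation}\label{ker}
|C_t(x)|\lesssim t\wedge(\eps+|x|)^{-1},\qquad \int|\dot C_t(x)|(1+t|x|)\,dx\lesssim t^{-3}.
\end{equation}
Fix $T\ge N^4$ with $\theta_T=1$. Integrals in $t$ run over $[1,T]$ unless stated otherwise. Processes are constant after time $T$, and \emph{a process written without a time index is evaluated at $T$}.

Given a cylindrical Brownian motion $W$ in $L^2(\Lambda;\R^N)$, let $Z_t=\int_1^tJ_s\,dW_s$. Its components are independent with covariance $C_t$. A \emph{drift} is a progressively measurable process $u$ such that $\int\|u_t\|_{L^2}^2dt$ has all moments. Set
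\[
\cF(u)=L^{-3}\E V\Big(Z+\int J_tu_t\,dt\Big)+\frac12\int\|u_t\|_2^2\,dt .
\]
We use the variational formula in F\"ollmer's form; see \cite{BD,Leh}.

\begin{lemma}\label{lem:BD}
On a suitable filtered probability space there are $W$ and a drift $u^*$ such that $\Phi=Z+\int J_tu_t^*dt$ has law $\nu^N_\eps$, and $\cF(u^*)\le\cF(u)$ for every drift $u$. The law of $(W,u^*)$ is invariant under translations and under $O(N)$.
\end{lemma}

\begin{proof}
Let $\beta$ be the canonical process on Wiener space. Tilt Wiener measure by the density $D\propto\exp(-V(\int J\,d\beta))$, which is positive and bounded. By martingale representation, $D$ is the stochastic exponential of $\int\la u^*,d\beta\ra$ for a unique $u^*$. Uniqueness gives the invariances. Under the tilted measure, $W=\beta-\int u^*$ is a Brownian motion, and
\[
\log D=\int\la u^*,dW\ra+\frac12\int\|u^*\|_{L^2}^2 .
\]
The left side is bounded above. Cauchy--Schwarz with the stochastic exponential of $-\frac12\int\la u^*,dW\ra$ therefore gives $\E\exp(\frac1{16}\int\|u^*\|_{L^2}^2)<\infty$. So $u^*$ is a drift, and taking expectations gives $L^3\cF(u^*)=-\log\E e^{-V(Z)}$.

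For any drift $u$, the law of $W+\int u$ has entropy at most $\frac12\E\int\|u\|_{L^2}^2$ relative to Wiener measure \cite[Proposition 1]{Leh}. The Gibbs variational principle then gives $L^3\cF(u)\ge-\log\E e^{-V(Z)}$.
\end{proof}

We will use the following identity. If $M$ is a martingale and $f$ is adapted and absolutely continuous, and both $M_T$ and $|f_\tau|+\int|\dot f_t|dt$ have all moments, then
\begin{equation}\label{mart}
(M_T,f_T)=(M_\tau,f_\tau)+\int_\tau^T(M_t,\dot f_t)\,dt .
\end{equation}

\subsection{Renormalization}
Let $a_t=C_t(0)$ and
\begin{gather*}
z_t=N^{-1/2}Z_t,\qquad \chi_t=N^{-1/2}\Wick{|Z_t|^2},\qquad \pi_t=\frac\lambda N\big(|Z_t|^2-(N+2)a_t\big),\\
F_t=\pi_tZ_t=\frac\lambda N\Wick{|Z_t|^2Z_t},\qquad
U_t=\pi_t\Id+2\lambda z_t\otimes z_t=\frac\lambda N\Wick{|Z_t|^2\Id+2Z_t\otimes Z_t}.
\end{gather*}
The processes $z,\chi,F,U$ are martingales. Wick's formula gives
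\[
\E\,U_s(x)U_s(y)=\frac{6(N+2)\lambda^2}{N^2}C_s(x-y)^2\,\Id.
\]
Accordingly, for $s\le t$ we put
\[
\gamma_{s,t}=\frac{6(N+2)\lambda^2}{N^2}\int\dot C_t(y)C_s(y)^2dy,\qquad \delta_t=\int_1^t\gamma_{s,s}\,ds .
\]
Then $\delta_T=\delta$, and
\[
|\gamma_{s,t}|\lesssim N^{-1}s^2t^{-3},\qquad |\dot\delta_t|\lesssim(Nt)^{-1},\qquad |\delta_t|\lesssim N^{-1}\log t.
\]

\begin{lemma}\label{lem:wick}
Let $2\le n\le5$, $t_1,\dots,t_n\le t$ and $y_1,\dots,y_n\in\Lambda$. Let $\mathsf A$ be a linear map from $(\R^N)^{\otimes n}$ to a Euclidean space, with Hilbert--Schmidt norm $|\mathsf A|$. Then the field
\[
f(x)=\mathsf A\big(\Wick{Z_{t_1}(x+y_1)\otimes\dots\otimes Z_{t_n}(x+y_n)}\big)
\]
satisfies $f=O(|\mathsf A|t^{n/2})$, and $\|f\|_{-\alpha,p}\lesssim|\mathsf A|t^{n/2-\alpha}$ for $0\le\alpha\le1$ and $p<\infty$.
\end{lemma}

\begin{proof}
It suffices to take $p=2$. By Wick's formula, $\E f(0)\cdot f(x)$ is a sum of $n!$ products of $n$ covariances, with coefficients bounded by $|\mathsf A|^2$. By \eqref{ker}, it is $\lesssim|\mathsf A|^2t^n$. It is also $\lesssim|\mathsf A|^2t^{n-2}\sum_w(\eps+|x+w|)^{-2}$, where $w$ runs over the differences $y_i-y_{i'}$.

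The kernel $\varphi_j$ of $\Delta_j^2$ satisfies $\|\varphi_j\|_{L^1}\lesssim1$ and $\|\varphi_j\|_{L^\infty}\lesssim2^{3j}$, and it vanishes unless $2^j\lesssim\eps^{-1}$. Splitting at $|x+w|=2^{-j}$ gives $\int|\varphi_j(x)|(\eps+|x+w|)^{-2}dx\lesssim2^{2j}$. Hence $\|\Delta_jf\|_2\lesssim|\mathsf A|t^{n/2}(1\wedge2^j/t)$.
\end{proof}

The tensors that define $z,\chi,F,U$ have norm $\lesssim1$. Contracting indices of one tensor with indices of another yields a tensor whose norm is at most the product of the two norms. By Wick's product formula, Lemma \ref{lem:wick} therefore applies, uniformly in $N$, to every chaos component of order at least two in a product of two of these fields. We record the basic bounds, for $t\le s$:
\begin{equation}\label{basic}
\begin{gathered}
z_t=O(t^{1/2}),\qquad \chi_t=O(t),\qquad U_t=O(t),\qquad F_t=O(t^{3/2}),\qquad \pi_t=O(N^{-1/2}t),\\
\|z_t\|_{-1/2,p}+\|\chi_t\|_{-1,p}\lesssim1,\qquad
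z_s\cdot z_t(\cdot+y)-C_t(y)=O\big(N^{-1/2}\sqrt{st}\,\big).
\end{gathered}
\end{equation}

The next lemma expresses the cancellation behind the logarithmic counterterm. The fields in it need not be adapted.

\begin{lemma}\label{lem:com}
Let $s\le t$ and $1/p_1+1/p_2<1$. For all random fields $f,g$ with values in $\R^N$,
\begin{equation}\label{com1}
\big|(J_tU_sf,J_tU_sg)-\gamma_{s,t}(f,g)\big|\lesssim t^{-5/4}\|f\|_{1/2,p_1}\|g\|_{1/2,p_2}.
\end{equation}
If in addition $s\le N^4$, then for every $q>2$,
\begin{equation}\label{com2}
\|J_tU_sf\|_2\lesssim t^{-5/8}\|f\|_{1/2,q},\qquad \|J_tU_sf\|_{4/3}\lesssim t^{-9/16}\|f\|_{1/2,2}.
\end{equation}
\end{lemma}

\begin{proof}
The first pairing in \eqref{com1} is the average of
\[
\int\dot C_t(y)\,f(x)\cdot U_s(x)U_s(x-y)g(x-y)\,dy.
\]
By H\"older's inequality and Lemma \ref{lem:besov}(i), replacing $g(x-y)$ by $g(x)$ costs $t^{-3}t^2t^{-1/2}$ times the two norms. What remains of the left side of \eqref{com1} is $|(G,f\otimes g)|$, where
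\[
G(x)=\int\dot C_t(y)U_s(x)U_s(x-y)\,dy-\gamma_{s,t}\Id .
\]
This field has only a second and a fourth chaos component. Lemma \ref{lem:wick} gives $\|G\|_{-1/4,p}\lesssim t^{-5/4}$, and \eqref{com1} follows from Lemma \ref{lem:besov}(ii) and (iii).

If $s\le t\wedge N^4$, then $|\gamma_{s,t}|\lesssim t^{-5/4}$. This gives the first bound in \eqref{com2}. Consequently $f\mapsto J_tU_s\Delta_jf$ has norm $\lesssim t^{-5/8}2^{j/2}$ from $\|\cdot\|_3$ to $\|\cdot\|_2$. By H\"older's inequality, it has norm $\lesssim t^{-1/2}$ from $\|\cdot\|_{3/2}$ to $\|\cdot\|_1$. The Riesz--Thorin theorem gives the norm $\lesssim t^{-9/16}2^{j/4}$ from $\|\cdot\|_2$ to $\|\cdot\|_{4/3}$. Apply this to $\sum_{|i-j|\le2}\Delta_if$ and sum over $j$.
\end{proof}

\subsection{Additional stochastic terms}\label{sec:aux}
Let $B_t$ be convolution with the function $C_t(x)^2$, so that $B=B_T$ is the lattice version of the operator in Theorem \ref{th:2}. The kernel $2C_t(x)\dot C_t(x)$ of $\dot B_t$ is positive definite and has $L^1$ norm $\lesssim t^{-2}$. Hence
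\[
R_t=\lambda\big(1+\lambda(B-B_t)\big)^{-1}
\]
is a multiplier whose symbol is bounded above and below by positive constants. We have $\dot R_t=R_t\dot B_tR_t$. The symbols of $\dot R_t$ and $\lambda-R_t$ are $\lesssim t^{-2}$ and $\lesssim t^{-1}$ respectively. Define the martingale
\begin{equation}\label{sigma}
\sigma_t=\int_1^tR_s\,d\chi_s=R_t\chi_t-\int_1^t\dot R_s\chi_s\,ds .
\end{equation}
By \eqref{basic},
\[
\sigma_t=O(t),\qquad \sigma_t-\lambda\chi_t=O(t^{1/4}),\qquad \|\sigma_t\|_{-1,2}\lesssim1.
\]
Since $\int\dot B_t\sigma_t\,dt=\int(B-B_t)\,d\sigma_t$, we have the self-consistency equation
\begin{equation}\label{self}
\sigma=\lambda\chi-\lambda\int\dot B_t\sigma_t\,dt .
\end{equation}

Call $\varsigma$ a \emph{quadratic field} if $\varsigma=N^{-1/2}\sum_i\varsigma_i$, where each $\varsigma_i$ is the same translation covariant second chaos functional of $W_i$. Let $\varsigma\diamond z_s$ be the third chaos component of $\varsigma z_s$. The $i$-th coordinate of the difference between them is $N^{-1}$ times the first chaos component of $\varsigma_iZ_{i,s}$. Therefore
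\begin{equation}\label{diamond}
\varsigma z_s-\varsigma\diamond z_s=O(N^{-1/2}s^{1/2}\|\varsigma\|_2).
\end{equation}
Note that $F_t=\lambda\chi_t\diamond z_t$ and that $\sigma_t\diamond z_t$ is a martingale. The field $X$ in \eqref{dec} is defined by
\[
X_t=-\int_1^t\dot C_s(\sigma_s\diamond z_s)\,ds .
\]
It satisfies $\dot X_t=-\dot C_tF_t+O(t^{-2})=O(t^{-3/2})$. For $t\le s$, put
\[
\Gamma_{s,t}=U_s\dot X_t+\lambda(\dot B_t\sigma_t)\diamond z_s .
\]
This is a martingale in $s\ge t$. The next lemma shows that its two terms cancel to leading order in $N$.

\begin{lemma}\label{lem:gamma}
For $t\le s$,
\begin{gather}
2z_s\cdot\dot X_t+\dot B_t\sigma_t=O(N^{-1/2}s^{1/2}t^{-3/2}),\qquad \Gamma_{s,t}=O(N^{-1/2}s\,t^{-3/2}),\label{lln}\\
\|\Gamma_{t,t}+\dot\delta_tZ_t\|_{-3/4,2}\lesssim N^{-1/2}t^{-5/4}.\label{gam}
\end{gather}
\end{lemma}

\begin{proof}
Let $\varsigma$ be a quadratic field and $h=\dot C_t(\varsigma\diamond z_t)$. By \eqref{diamond} and the last bound in \eqref{basic},
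\[
2z_s\cdot h=\dot B_t\varsigma+O(N^{-1/2}s^{1/2}t^{-5/2}\|\varsigma\|_2).
\]
Since $U_sh=\pi_sh+2\lambda(z_s\cdot h)z_s$, a second use of \eqref{diamond} gives
\begin{equation}\label{gen}
U_sh=\lambda(\dot B_t\varsigma)\diamond z_s+O(N^{-1/2}s\,t^{-5/2}\|\varsigma\|_2).
\end{equation}
The choice $\varsigma=\sigma_t$ proves \eqref{lln}.

To prove \eqref{gam}, write $\sigma_t=\lambda\chi_t+(\sigma_t-\lambda\chi_t)$. By \eqref{gen}, the second summand contributes $O(N^{-1/2}t^{-5/4})$. The first contributes $-U_t\dot C_tF_t+\lambda^2(\dot B_t\chi_t)\diamond z_t$. With $\phi=Z_t(x)$, $\psi=Z_t(y)$ and $c=C_t(x-y)$, Wick's formula reads
\begin{align*}
\frac{N^2}{\lambda^2}U_t(x)F_t(y)={}&\Wick{\big(|\phi|^2\psi+2(\phi\cdot\psi)\phi\big)|\psi|^2}
+8c\Wick{(\phi\cdot\psi)\psi+|\psi|^2\phi}\\
&+2Nc\Wick{|\psi|^2\phi}+6(N+2)c^2\psi .
\end{align*}
Multiply by $-\lambda^2N^{-2}\dot C_t(x-y)$ and integrate over $y$. The third term cancels $\lambda^2(\dot B_t\chi_t)\diamond z_t$ exactly. The tensors in the first two terms then have norms $\lesssim N^{-1/2}$ and $\lesssim N^{-1}$. By Lemma \ref{lem:wick}, these terms contribute $\lesssim N^{-1/2}t^{-3}t^{5/2-3/4}$.

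The last term gives $-k_t*Z_t$, where $\int k_t=\dot\delta_t$ and $\int|k_t(y)|(1+t|y|)dy\lesssim(Nt)^{-1}$. Thus $\dot\delta_tZ_t-k_t*Z_t$ is obtained from $Z_t$ by a multiplier of size $\lesssim(Nt)^{-1}(\la\xi\ra/t)^{3/4}$. Since $\|Z_t\|_2\lesssim\sqrt{Nt}$, the bound \eqref{gam} follows.
\end{proof}

\subsection{Decomposition}
Set $\Xi_t=\int_1^t\Gamma_{t,s}\,ds$. By \eqref{lln}, $\Xi_t=O(N^{-1/2}t)$. Define a correction $\tilde X$, with $\tilde X_1=0$, by the linear differential equation
\[
\partial_t\tilde X_t=J_t\tilde u_t,\qquad \tilde u_t=-J_t\big(\Xi_t+\mathbf 1_{\{|U_t|\le t^{3/2}\}}U_t\tilde X_t\big).
\]
The indicator is taken pointwise in $x$. For every $p<\infty$ we have
\[
\|\partial_t\tilde X_t\|_p\lesssim N^{-1/2}t^{-2}+t^{-3/2}\|\tilde X_t\|_p,
\]
so Gronwall's lemma gives $\tilde X_t=O(N^{-1/2})$. Moreover $|U_t|\mathbf 1_{\{|U_t|>t^{3/2}\}}\le t^{-3}|U_t|^3=O(1)$. H\"older's inequality now gives
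\begin{equation}\label{tilde}
\tilde u_t=O(N^{-1/2}t^{-1/2}),\qquad \|\tilde X_t\|_{1,p}\lesssim N^{-1/2},\qquad
\tilde u_t+J_t(\Xi_t+U_t\tilde X_t)=O(N^{-1/2}t^{-3/2}).
\end{equation}
Our approximate minimizer and the corresponding fields are
\[
\bar u_t=-J_t(\sigma_t\diamond z_t)+\tilde u_t,\qquad \bar X_t=X_t+\tilde X_t,\qquad\bar\Phi_t=Z_t+\bar X_t .
\]
They are covariant under translations and under $O(N)$. We have $\partial_t\bar X_t=-\dot C_tF_t+O(t^{-2})$, and this field has frequencies in $[t,2t]$. Hence $\|\bar X_t\|_{1/2,p}\lesssim1$ and $\|\bar X_t\|_{5/8,p}\lesssim t^{1/8}$. The same bounds hold for $X$.

\begin{lemma}\label{lem:prod}
Let $\bullet$ be the scalar product or the tensor product, and let $p<\infty$. Then
\begin{gather}
\|z\bullet\partial_t\bar X_t\|_{-1/2,p}\lesssim t^{-3/2},\label{prod1}\\
\|z\bullet\bar X\|_{-1/2,p}+\big\||\bar X|^2z\big\|_{-1/2,p}+\|(z\cdot\bar X)\bar X\|_{-1/2,p}\lesssim1 .\label{prod2}
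\end{gather}
The bound \eqref{prod1} also holds with $X$ in place of $\bar X$. It remains true, uniformly in $K$, when $S_K$ is applied to both factors.
\end{lemma}

\begin{proof}
Write $z=z_{4t}+(z-z_{4t})$. The second summand has frequencies at least $4t$, so its contribution to \eqref{prod1} is bounded by Lemma \ref{lem:besov}(v). For the first summand, we may replace $\partial_t\bar X_t$ by $-\dot C_tF_t$ with an error $O(t^{-3/2})$. The product $z_{4t}\bullet\dot C_tF_t$ has only a second and a fourth chaos component, so Lemma \ref{lem:wick} bounds it by $t^{-3}t^{2-1/2}$. The same argument proves the variants, since Lemma \ref{lem:wick} allows translations.

Integrating \eqref{prod1} bounds $z\bullet\bar X$. The other two fields in \eqref{prod2} are time integrals of products of $z\bullet\partial_t\bar X_t$ with $\bar X_t$. By Lemma \ref{lem:besov}(iv), these products have norm $\lesssim t^{-3/2+1/8}$, which is integrable.
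\end{proof}

Write an arbitrary drift as $u=\bar u+N^{-1/2}v$, and let $Y_t=\int_1^tJ_sv_s\,ds$. Taylor's formula for the quartic polynomial $V$ gives
\begin{equation}\label{taylor}
N\big(\cF(u)-\cF(\bar u)\big)=\Theta(v)+\cG(v),
\end{equation}
where
\begin{align*}
\Theta(v)&=\sqrt N\Big[\int(\bar u_t,v_t)\,dt+(F+U\bar X+\delta\bar\Phi+P,\,Y)\Big],\\
\cG(v)&=\frac12\int\|v_t\|_2^2dt+\frac12\big((U+\delta+Q)Y,Y\big)+\frac{\lambda}{N^{3/2}}(\bar\Phi\cdot Y,|Y|^2)+\frac\lambda{4N^2}\|Y\|_4^4,
\end{align*}
and
\begin{align*}
P&=\frac rN\bar\Phi+\frac\lambda N\big(|\bar X|^2Z+2(Z\cdot\bar X)\bar X+|\bar X|^2\bar X\big),\\
Q&=\frac1N\big(r+2\lambda Z\cdot\bar X+\lambda|\bar X|^2\big)\Id+\frac{2\lambda}N\big(Z\otimes\bar X+\bar X\otimes Z+\bar X\otimes\bar X\big).
\end{align*}
By Lemma \ref{lem:prod}, three fields have $\|\cdot\|_{-1/2,p}$ norm $\lesssim N^{-1/2}$: the vector $P$, the scalar coefficient of $\Id$ in $Q$, and the remaining matrix in $Q$.

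\section{Uniform in $N$ estimates}\label{sec:uni}

From now on we fix
\[
\eta=\frac1{400},\qquad \frac1q=\frac12-\eta,\qquad \tau=N^{1/4}.
\]
The main result of this section is the following.

\begin{theorem}\label{th:uni}
The field of Lemma \ref{lem:BD} can be written as $\Phi=Z+X+N^{-1/2}\hat Y$, where
\[
\|\hat Y\|_{7/8,2}\lesssim1,\qquad \|\hat Y\|_q\lesssim N^{1/100},\qquad \|\hat Y\|_4^4\lesssim N^{2+1/40}.
\]
The law of $(W,\hat Y)$ is invariant under translations and under $O(N)$.
\end{theorem}

We measure a drift $v$ by the four quantities
\[
\tn v^2=\int t^{-1/4}\|v_t\|_2^2dt,\qquad [v]^2=\sup_t\int_t^{2t\wedge T}\|v_s\|_2^2ds,\qquad
\cY=\|Y\|_{3/4,q},\qquad w=\frac1N\|Y\|_4^2 .
\]
Since $\Delta_jJ_s=0$ unless $s$ is comparable to $2^j$, we have
\begin{equation}\label{Yreg}
\|Y_t\|_{7/8,2}\lesssim\tn v,\qquad\|Y_t\|_{1,2}\lesssim[v].
\end{equation}
The process $\theta_tY=\theta_tY_t$ is adapted. Define
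\[
\ell_t=v_t+\mathbf 1_{\{t\ge\tau\}}J_tU_t\theta_tY,\qquad
\cD(v)=\frac12\int\|\ell_t\|_2^2dt+\frac\lambda4\big\|N^{-1}|Y|^2+2z_\tau\cdot Y\big\|_2^2 .
\]

\begin{proposition}\label{pr:lin}
For every drift $v$, we have $|\Theta(v)|\lesssim\tn v$.
\end{proposition}

\begin{proposition}\label{pr:non}
For every drift $v$, we have $|\cG(v)-\cD(v)|\lesssim\tau^{-1/8}\,\cY\,(\cY+[v]+w)$.
\end{proposition}

\subsection{Proof of Theorem \ref{th:uni} from the two propositions}
Take $v=\sqrt N(u^*-\bar u)$. Put $d=1+\cD(v)^{1/2}$ and $y=\|Y\|_q$. These quantities are finite, because the lattice is finite and $v$ is a drift.

\smallskip\noindent\textsc{Step 1} (Quantities controlled by $d$ and $y$).
By H\"older's inequality, $\|v_t-\ell_t\|_2\lesssim\mathbf 1_{\{t\ge\tau\}}t^{-1/2}y$. Hence
\begin{equation}\label{s1}
[v]\lesssim d+y,\qquad \|Y\|_2\lesssim d+y/\tau,\qquad \tn v\lesssim d+\tau^{-1/8}y .
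\end{equation}
Lemma \ref{lem:wick} gives $\|\Wick{z_\tau\otimes z_\tau}\|_{-1+\eta,1/\eta}\lesssim\tau^\eta$. Lemma \ref{lem:besov}(iii) and \eqref{Yreg} give $\|Y\otimes Y\|_{1,1/(1-\eta)}\lesssim[v]y$. Therefore
\[
\|z_\tau\cdot Y\|_2^2=\frac{a_\tau}N\|Y\|_2^2+(\Wick{z_\tau\otimes z_\tau},Y\otimes Y)\lesssim y^2+\tau^\eta[v]\,y .
\]
The square in $\cD$ now controls the quartic term:
\begin{equation}\label{s2}
w\lesssim d+\|z_\tau\cdot Y\|_2\lesssim N^\eta(d+y).
\end{equation}

\smallskip\noindent\textsc{Step 2} (Elimination of $y$).
Interpolating between $\|\cdot\|_2$ and $\|\cdot\|_4$, we get
\[
y\le\|Y\|_2^{1-4\eta}(Nw)^{2\eta}\lesssim N^{3\eta}(d+y/\tau)^{1-4\eta}(d+y)^{2\eta}.
\]
Suppose that $y\ge d$. Since $N^{3\eta}\le\tau^{1-4\eta}$, this implies $y^{1-2\eta}\lesssim N^{3\eta}d^{1-4\eta}+y^{1-4\eta}$. So in all cases $y\lesssim N^{4\eta}d$. Inserting this in \eqref{s1} and \eqref{s2} gives
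\[
\tn v\lesssim d,\qquad [v]\lesssim N^{4\eta}d,\qquad w\lesssim N^{5\eta}d .
\]
The same interpolation, applied to each $\Delta_jY$, gives
\[
\cY\lesssim[v]^{1-4\eta}(Nw)^{2\eta}\lesssim N^{6\eta}d^{1-2\eta}.
\]

\smallskip\noindent\textsc{Step 3} (Conclusion).
Since $12\eta\le\frac1{32}$, Proposition \ref{pr:non} yields $|\cG-\cD|\lesssim d^{2-2\eta}$. Proposition \ref{pr:lin} yields $|\Theta|\lesssim d$. By the minimality of $u^*$ and \eqref{taylor}, we have $\Theta+\cG\le0$. Thus $(d-1)^2\lesssim d^{2-2\eta}$, and so $d\lesssim1$.

Set $\hat Y=Y+\sqrt N\tilde X$. The three bounds follow from Step 2, \eqref{Yreg} and \eqref{tilde}. The invariance follows from Lemma \ref{lem:BD} and the covariance of $\bar u$.\qed

\subsection{Proof of Proposition \ref{pr:lin}}
By \eqref{mart},
\[
\int(\bar u_t,v_t)\,dt=-(\sigma\diamond z,Y)+\int(\tilde u_t,v_t)\,dt.
\]
By \eqref{self}, we have $F+UX-\sigma\diamond z=\Xi_T$. Put $\Psi_t=\Xi_t+U_t\tilde X_t+\delta_t\bar\Phi_t$. Then
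\[
N^{-1/2}\Theta(v)=\int(\tilde u_t,v_t)\,dt+(\Psi_T,Y)+(P,Y).
\]
The process $\Psi_t-\int_1^t\psi_s\,ds$ is a martingale, where
\[
\psi_t=\big(\Gamma_{t,t}+\dot\delta_tZ_t+\delta_t\partial_t\bar X_t\big)+\big(U_tJ_t\tilde u_t+\dot\delta_t\bar X_t\big)=:\psi^1_t+\psi_t^2 .
\]
Applying \eqref{mart} once more, we obtain
\begin{equation}\label{lin}
N^{-1/2}\Theta(v)=\int(\tilde u_t+J_t\Psi_t,v_t)\,dt+\int(\psi^1_t,Y_t)\,dt+(P,Y)+\int(\psi^2_t,Y_t)\,dt .
\end{equation}
We show that each term is $\lesssim N^{-1/2}\tn v$.

By \eqref{tilde} and $|\delta_t|\lesssim N^{-1}\log t$, we have $\tilde u_t+J_t\Psi_t=O(N^{-1/2}t^{-3/4})$. Cauchy--Schwarz then bounds the first term. By \eqref{gam}, $\|\psi_t^1\|_{-3/4,2}\lesssim N^{-1/2}t^{-5/4}$. Also $\|P\|_{-1/2,2}\lesssim N^{-1/2}$. Duality and \eqref{Yreg} bound the second and third terms.

The last integrand in \eqref{lin} is
\[
(\psi_t^2,Y_t)=(\tilde u_t,J_tU_tY_t)+\dot\delta_t(\bar X_t,Y_t).
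\]
For $t\le N^4$ we estimate the two summands separately. By \eqref{tilde} and the second bound in \eqref{com2}, their sum is $\lesssim(N^{-1/2}t^{-17/16}+N^{-1}t^{-1})\tn v$. The integral of this over $[1,N^4]$ is $\lesssim N^{-1/2}\tn v$.

For $t>N^4$ we use the cancellation between the two summands. Since
\[
\Xi_t-U_tX_t=\lambda\Big(\int_1^t\dot B_s\sigma_s\,ds\Big)\diamond z_t=O(t^{3/4}),
\]
the last bound in \eqref{tilde} gives $\tilde u_t=-J_tU_t\bar X_t+O(t^{-3/4})$. H\"older's inequality gives $\|J_tU_tY_t\|_{4/3}\lesssim t^{-1/2}\tn v$. We apply \eqref{com1} with $f=\bar X_t$, $g=Y_t$, $p_1=4$ and $p_2=2$, and find $|(\psi_t^2,Y_t)|\lesssim t^{-5/4}\tn v$. The integral of this over $t>N^4$ is $\lesssim N^{-1}\tn v$.\qed

\subsection{Proof of Proposition \ref{pr:non}}
For $t\ge\tau$, let $M_t=U_t-U_\tau$ and $Y_t^\sharp=Y_t-\theta_tY$. Then $M_\tau=0$ and $Y_T^\sharp=0$. Apply \eqref{mart} with $f_t=Y_t\otimes Y_t-Y_t^\sharp\otimes Y_t^\sharp$. Since $M_t$ is symmetric, this gives
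\[
\frac12\big((U-U_\tau)Y,Y\big)=\int_\tau^T\Big[(J_tM_t\theta_tY,v_t)+(M_tY^\sharp_t,\dot\theta_tY)\Big]dt .
\]
We also have
\[
\frac12(U_\tau Y,Y)=\lambda\|z_\tau\cdot Y\|_2^2+\frac12(\pi_\tau,|Y|^2).
\]
Completing the two squares in $\cD$, we obtain $\cG-\cD=I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&=\frac12\big((\pi_\tau+Q)Y,Y\big),\\
I_2&=\frac\lambda N\big(z-z_\tau+N^{-1/2}\bar X,\,|Y|^2Y\big),\\
I_3&=\int_\tau^T\Big[(M_tY_t^\sharp,\dot\theta_tY)-(J_tU_\tau\theta_tY,v_t)\Big]dt,\\
I_4&=\frac12\delta_\tau\|Y\|_2^2+\frac12\int_\tau^T\Big[\dot\delta_t\|Y\|_2^2-\|J_tU_t\theta_tY\|_2^2\Big]dt .
\end{align*}

\emph{The term $I_1$.} By Lemma \ref{lem:besov}(iii), both $|Y|^2$ and $Y\otimes Y$ have $\|\cdot\|_{3/4,q/2}$ norm $\lesssim\cY^2$. The bounds on $\pi_\tau$ and $Q$ give $|I_1|\lesssim N^{-1/2}\tau\cY^2=\tau^{-1}\cY^2$.

\emph{The term $I_2$.} The same lemma gives
\[
\big\||Y|^2Y\big\|_{3/4,1/(1-\eta)}\lesssim\cY\|Y\|_4^2=N\cY w.
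\]
The other factor in $I_2$ has $\|\cdot\|_{-5/8,1/\eta}$ norm $\lesssim\tau^{-1/8}$. Hence $|I_2|\lesssim\tau^{-1/8}\cY w$.

\emph{The term $I_3$.} We have $M_t=O(t)$, $\|Y_t^\sharp\|_2\lesssim t^{-1}[v]$ and $\|\dot\theta_tY\|_q\lesssim t^{-7/4}\cY$. By \eqref{com2}, $\|J_tU_\tau\theta_tY\|_2\lesssim t^{-5/8}\cY$. Summing over dyadic intervals of $t$ gives $|I_3|\lesssim\tau^{-1/8}\cY[v]$.

\emph{The term $I_4$.} We use \eqref{com1} together with $\big|\|Y\|_2^2-\|\theta_tY\|_2^2\big|\lesssim t^{-3/4}\cY^2$. These show that the integrand is $\lesssim t^{-5/4}\cY^2$ in absolute value. Since $|\delta_\tau|\lesssim N^{-1}\log\tau$, we get $|I_4|\lesssim\tau^{-1/4}\cY^2$.\qed

\section{Convergence of measures and of observables}\label{sec:con}

We write $\mathrm W_2$ for the quadratic Wasserstein distance on a Euclidean space. The superscripts $\le$ and $>$ refer to the components $i\le k$ and $i>k$. For a quadratic field they denote the corresponding partial sums, with the same factor $N^{-1/2}$. Thus $\sigma=\sigma^\le+\sigma^>$.

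\subsection{The upper bound}
Let $\mathfrak H=L^2([1,T];L^2(\Lambda;\R^N))$. For a random element $b$ of $\mathfrak H$, let $\partial_b$ be the Malliavin derivative in the direction $b$. Let $\operatorname{div}$ be the adjoint of the Malliavin derivative. It agrees with the It\^o integral on adapted integrands \cite[Section 1.3]{Nua}. Flows on Wiener space go back to Cruzeiro \cite{Cru}; we need only the following elementary consequence of the finite dimensional theory.

\begin{lemma}\label{lem:flow}
Let $b$ be an $\mathfrak H$-valued element of a finite sum of Wiener chaoses, with $\operatorname{div}b=0$. Let $G$ be an element of the first chaos with values in a Euclidean space. Then
\[
\mathrm W_2\big(\Law(G+\partial_bG),\Law(G)\big)\le\tfrac12\big(\E|\partial_b\partial_bG|^2\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Choose an orthonormal basis of $\mathfrak H$, with Gaussian coordinates $\xi_1,\xi_2,\dots$, such that $G$ depends on finitely many of them. For large $n$, let $b^n$ be the projection of $\E[b\,|\,\xi_1,\dots,\xi_n]$ onto the first $n$ basis vectors. This is a polynomial vector field on $\R^n$, and
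\[
\operatorname{div}b^n=\E[\operatorname{div}b\,|\,\xi_1,\dots,\xi_n]=0.
\]
By Liouville's theorem, its flow $\xi(s)$ preserves the Gaussian measure wherever it is defined. The expected length of a trajectory, up to time $1$ or explosion, is therefore at most $\E|b^n|<\infty$. So almost no trajectory explodes. By Taylor's formula,
\[
G(\xi(1))=G+\partial_{b^n}G+\int_0^1(1-s)\,(\partial_{b^n}\partial_{b^n}G)(\xi(s))\,ds .
\]
Each $\xi(s)$ is standard Gaussian, so this proves the claim for $b^n$. As $n\to\infty$, the chaos kernels of $b^n$ converge to those of $b$. By hypercontractivity, $b^n$ and its Malliavin derivative converge in every $L^p$ with $p<\infty$, and we can pass to the limit.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{th:1}]
Let $\omega=\sqrt{k/N}$. By Lemma \ref{lem:wick} and \eqref{sigma},
\[
z_t^\le=O(\omega t^{1/2}),\qquad \sigma_t^\le=O(\omega t),\qquad\|\chi_t^\le\|_{-1,2}\lesssim\omega .
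\]
Define a vector field $b$ by
\[
b_t^\le=-J_t(\sigma_t^>z_t^\le),\qquad b_t^>=J_t\big(z_t^>\,R_t(\chi^\le-\chi_t^\le)\big).
\]

\smallskip\noindent\textsc{Step 1} (The divergence vanishes).
The process $b^\le$ is adapted, and $b^>$ is adapted once we condition on $W^\le$. We have $d\chi_t^\le=2z_t^\le\cdot J_t\,dW_t^\le$, and likewise for $\chi^>$. Hence
\[
2\operatorname{div}b=-\int\la\sigma_t^>,d\chi_t^\le\ra+\int\la\chi^\le-\chi_t^\le,d\sigma_t^>\ra .
\]
This is zero by It\^o's product rule for the independent martingales $\chi^\le$ and $\sigma^>$.

\smallskip\noindent\textsc{Step 2} (The first derivative).
We have $\partial_bZ_t=\int_1^tJ_sb_s\,ds$. Consequently
\[
X^\le-\partial_bZ^\le=-\int\dot C_t(\sigma_t^\le\diamond z_t^\le)\,dt .
\]
Since $\sigma^\le_t\diamond z^\le_t=O(\omega^2t^{3/2})$, this field has $\|\cdot\|_{1/2,2}$ norm $\lesssim\omega^2$. By Theorem \ref{th:uni} and exchangeability, $N^{-1/2}\|\hat Y^\le\|_{1/2,2}\lesssim N^{-1/2}\omega\le\omega^2$. Therefore
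\begin{equation}\label{up1}
\|\Phi^\le-Z^\le-\partial_bZ^\le\|_{1/2,2}\lesssim k/N .
\end{equation}

\smallskip\noindent\textsc{Step 3} (The second derivative).
Both $J_t$ and $z_t$ involve only frequencies below $2t$. In the definition of $b_t^>$ we may therefore replace $\chi^\le-\chi^\le_t$ by $S_{4t}(\chi^\le-\chi^\le_t)$, which is $O(\omega t)$. It follows that $b_t=O(\omega)$, and hence $\partial_bZ_t=O(\omega)$.

Next, $\partial_b\chi_t^>=2z_t^>\cdot\partial_bZ_t^>=O(\omega t^{1/2})$. By the second formula in \eqref{sigma}, also $\partial_b\sigma_t^>=O(\omega t^{1/2})$. Thus
\[
\partial_bb_t^\le=-J_t\big(z_t^\le\,\partial_b\sigma_t^>+N^{-1/2}\sigma_t^>\,\partial_bZ_t^\le\big)=O(\omega^2t^{-1/2}).
\]
Since $\partial_b\partial_bZ^\le=\int J_t\partial_bb_t^\le\,dt$, we conclude that
\begin{equation}\label{up2}
\|\partial_b\partial_bZ^\le\|_{1,2}\lesssim k/N .
\end{equation}

\smallskip\noindent\textsc{Step 4} (Conclusion).
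For $\alpha<\frac12$ we have $\|(4-\Delta_\eps)^{\alpha/2}f\|_2\lesssim\|f\|_{1/2,2}$. Apply Lemma \ref{lem:flow} to $G=Z^\le$, with the normalized lattice $H^\alpha$ norm. Together with \eqref{up1} and \eqref{up2}, it gives a coupling of $\Phi^\le$ with $k$ independent lattice free fields at distance $\lesssim k/N$.

After interpolation, the lattice and continuum $H^\alpha$ norms are uniformly equivalent. As $\eps\to0$, the lattice free field converges in law to $\nu$, and the couplings are tight in $H^{-1}$. The cost is lower semicontinuous, so the bound passes to $\nu^N_k$.
\end{proof}

\subsection{The lower bound}
Let $f$ be the multiple of the kernel of $S_3$ for which $\la f,Cf\ra=1$. The normalizing factor is bounded above and below, so $\|f\|_{L^1}+\|f\|_{L^{4/3}}\lesssim1$. For a field $h$ we write $h(f)=\la h,f\ra$.

\begin{proposition}\label{pr:low}
There is $N_0$ such that, for $N\ge N_0$ and $1\le k\le N$,
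\[
\mathrm W_2\big(\Law(\Phi^\le(f)),\mathcal N(0,\Id_k)\big)\gtrsim k/N .
\]
\end{proposition}

\begin{proof}
In this proof, $o(1)$ refers to $N\to\infty$ and is uniform in $k,L,\eps$.

\smallskip\noindent\textsc{Step 1} (Truncation).
Let
\[
y=\hat Y(f),\qquad y'=y\mathbf 1_{\{|y|\le N^{5/4}\}},\qquad x=Z(f)+X(f)+N^{-1/2}y'.
\]
These are rotation invariant random vectors in $\R^N$. By stationarity, the $L^p$ norm of $y$ is $\lesssim\|\hat Y\|_p$. Theorem \ref{th:uni} therefore gives
\[
\E|y|^2\lesssim1,\qquad \E|y-y'|^2\le N^{-5/2}\E|y|^4=o(1),\qquad \E|y'|^6\le N^{5/2}\E|y|^4\lesssim N^5 .
\]
By rotation invariance,
\[
\E|\Phi^\le(f)-x^\le|^2=o(1)\,k/N^2,\qquad \E|N^{-1/2}y'^{\le}|^6\lesssim k^3/N\le k^2.
\]
It suffices to prove the claim for $x^\le$. The variable $\varrho=\big||x^\le|-\sqrt k\big|$ satisfies
\begin{equation}\label{rho}
\E\varrho^2\lesssim1,\qquad\E\varrho^6\lesssim k^2,
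\end{equation}
because $\big||Z^\le(f)|-\sqrt k\big|$ and $|X(f)|$ have bounded moments of all orders.

\smallskip\noindent\textsc{Step 2} (The variance of the squared length).
Let $\zeta=N^{-1/2}(|x|^2-N)$ and $\zeta_t=N^{-1/2}\Wick{|Z_t(f)|^2}$. Expand $|x|^2$. By Theorem \ref{th:uni}, the terms containing $y'$ contribute $\lesssim N^{-1/2}\|\hat Y\|_q+N^{-3/2}\|\hat Y\|_4^2=o(1)$ to $\zeta$ in $L^2$. Hence
\[
\zeta=\zeta_T+2z(f)\cdot X(f)+o(1)\quad\text{in }L^2 .
\]
Put $g_t=C_tf$, $g=Cf$ and $h_t=g^2-g_t^2$. The derivative $\dot g_t$ is bounded in $L^1$ and vanishes for $t\ge6$. For $t\le6$, the law of large numbers gives $z(f)\cdot z_t=g_t+O(N^{-1/2})$. Together with \eqref{diamond}, this shows that in $L^2$,
\[
2z(f)\cdot X(f)=-\int\la2g_t\dot g_t,\sigma_t\ra\,dt+o(1)=-\int\la R_th_t,d\chi_t\ra+o(1).
\]
We have $\E\zeta_T^2=2$ and $\E\zeta_t\chi_t=2g_t^2$, and the covariance of $\chi_t$ is $2B_t$. Using $\dot R_t=R_t\dot B_tR_t$, we find
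\[
\E\zeta^2=2+\int\Big(4\la R_th_t,\dot h_t\ra+2\la h_t,\dot R_th_t\ra\Big)dt+o(1)=2-2\beta+o(1),
\]
where $\beta=\la g^2,R_1g^2\ra$. Since $1=\la f,g\ra\lesssim\|g\|_{L^4}$, we have $\beta\gtrsim\|g\|_{L^4}^4\gtrsim1$.

\smallskip\noindent\textsc{Step 3} (A test function).
On $\R^n$, let $H_n(x)=|x|^4-2(n+2)|x|^2+n(n+2)$. This polynomial has mean zero under the standard Gaussian law. By rotation invariance and Step 2,
\begin{align*}
\E H_k(x^\le)&=\frac{k(k+2)}{N(N+2)}\,\E H_N(x)=\frac{k(k+2)}{N(N+2)}\,\E\big[N\zeta^2-4\sqrt N\zeta-2N\big]\\
&=-\frac{k(k+2)}{N+2}\big(2\beta+o(1)\big).
\end{align*}
At radii within distance $\varrho$ of $\sqrt k$, the radial derivative of $H_k$ is $\lesssim k(1+\varrho)+\varrho^3$. The bounds \eqref{rho} hold both for $x^\le$ and for a standard Gaussian vector in $\R^k$. The mean value theorem and Cauchy--Schwarz therefore give
\[
|\E H_k(x^\le)|\lesssim k\,\mathrm W_2\big(\Law(x^\le),\mathcal N(0,\Id_k)\big).
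\]
The left side is $\gtrsim k^2/N$ for $N$ large, which proves the claim.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{th:1}]
As $\eps\to0$, the function $f$ has a bounded number of Fourier coefficients, and they converge. For fixed $N$, the fourth moment of $\Phi(f)$ is bounded uniformly in $\eps$ and $L$, by Theorem \ref{th:uni}. Hence Proposition \ref{pr:low} also holds under $\nu^N$.

Let $(\phi,\psi)$ be any coupling of $\nu^N_k$ and $\nu^{\otimes k}$. Both laws are translation invariant. So for each $x$, the pair $(f*\phi(x),f*\psi(x))$ couples the two laws in Proposition \ref{pr:low}. Averaging over $x$ gives
\[
(k/N)^2\lesssim L^{-3}\E\|f*(\phi-\psi)\|_{L^2}^2\lesssim L^{-3}\E\|(4-\Delta)^{\alpha/2}(\phi-\psi)\|_{L^2}^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Average the couplings of Theorem \ref{th:1} over translations, and extend them periodically. Their cost on the unit cube is $\lesssim(k/N)^2$, uniformly in $L$. The periodic free fields converge in law to the free field on $\R^3$. Taking $k=N$ gives tightness. The upper bound passes to any limit point by lower semicontinuity.

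The function $f$ is a normalized periodization of a fixed Schwartz function, and the normalizing factor converges as $L\to\infty$. The uniform fourth moment bound therefore carries Proposition \ref{pr:low} to the limit. Finally, $(4-\Delta)^{-\alpha/2}f$ is integrable. So for a stationary field $h$ we have $\E|h(f)|^2\lesssim\E\int_{[0,1]^3}|(4-\Delta)^{\alpha/2}h|^2$, and the lower bound follows.
\end{proof}

\subsection{Observables}\label{sec:obs}
On the lattice or in the continuum, define
\[
\cO_K=N^{-1/2}\big(|S_K\Phi|^2-N\,(S_K^2C)(0)\big).
\]
On the lattice we also allow $K=\infty$, with $S_\infty=1$.

\begin{lemma}\label{lem:obs}
On the lattice, for $K\ge1$ and $0<\kappa\le\frac18$,
\[
\|\cO_K\|_{-1,1}\lesssim1,\qquad\|\cO_K-\cO_\infty\|_{-1-\kappa,1}\lesssim K^{-\kappa},\qquad\|\cO_\infty-\sigma/\lambda\|_{-1,1}\lesssim N^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $H=X+N^{-1/2}\hat Y$, so that $\|H\|_{1/2,2}\lesssim1$. Then
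\begin{equation}\label{OK}
\cO_K=\frac{\Wick{|S_KZ|^2}}{\sqrt N}+2\int S_Kz\cdot S_K\dot X_t\,dt+\frac{2S_Kz\cdot S_K\hat Y}{\sqrt N}+\frac{|S_KH|^2}{\sqrt N}.
\end{equation}
The first bound follows from Lemmas \ref{lem:wick}, \ref{lem:prod} and \ref{lem:besov}(iv), together with Theorem \ref{th:uni}. The last two terms in \eqref{OK} have $\|\cdot\|_{-1,1}$ norm $\lesssim N^{-1/2}$.

For the second bound, we compare each term of \eqref{OK} with its value at $K=\infty$. For the first term, the difference has spectral density
\[
\lesssim L^{-3}\sum_{\la\xi'\ra\ge K}\la\xi'\ra^{-2}\la\xi-\xi'\ra^{-2}\lesssim(K\vee\la\xi\ra)^{-1}.
\]
Its $\|\cdot\|_{-1-\kappa,2}$ norm is therefore $\lesssim K^{-\kappa}$.

In the second term, the times $t\ge K/4$ contribute $\lesssim K^{-1/2}$ by Lemma \ref{lem:prod}. For $t<K/4$, the difference of the integrands is $(S_K-1)z\cdot\dot X_t$. By Lemma \ref{lem:besov}(v), its $\|\cdot\|_{-1,1}$ norm is $\lesssim K^{-1/2}t^{-3/2}$.

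For the last two terms we use Lemma \ref{lem:besov}(iv), H\"older's inequality and
\[
\|(1-S_K)z\|_{-5/8,2}+\|(1-S_K)\hat Y\|_{3/4,2}+\|(1-S_K)H\|_2\lesssim K^{-1/8}.
\]

For the third bound, \eqref{self} and \eqref{OK} reduce the problem to estimating $\int(2z\cdot\dot X_t+\dot B_t\sigma_t)\,dt$. The integrand has $\|\cdot\|_{-1,1}$ norm $\lesssim t^{-3/2}$, by Lemma \ref{lem:prod} and the bound $\|\sigma_t\|_{-1,2}\lesssim1$. This suffices for $t\ge\sqrt N$. For $t<\sqrt N$, write $z=z_s+(z-z_s)$ with $s=4\sqrt N$. By \eqref{lln} and Lemma \ref{lem:besov}(v), the integrand has norm
\[
\lesssim(N^{-1/2}s^{1/2}+s^{-1/2})\,t^{-3/2}\lesssim N^{-1/4}t^{-3/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
For finite $K$, the field $\cO_K$ is a polynomial in finitely many Fourier coefficients of $\Phi$, and the coefficients of this polynomial converge as $\eps\to0$. By Lemma \ref{lem:obs} and Fatou's lemma, the bounds
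\[
\|\cO_K\|_{-1,1}\lesssim1,\qquad \|\cO_K-\cO_{K'}\|_{-1-\kappa,1}\lesssim K^{-\kappa}\quad(K\le K'<\infty)
\]
hold under $\nu^N$. Hence $\cO^N:=\lim_{K\to\infty}\cO_K$ exists in $L^1(\nu^N;B_{1,1}^{-1-\kappa})$ for every $\kappa>0$. Moreover $\|\cO^N\|_{-1,1}\lesssim1$. By compact embedding, the sequence $(\cO^N)_N$ is tight in each of these spaces. It remains to prove \eqref{clt}. By approximation, we may assume that $g$ is a trigonometric polynomial.

Return to the lattice, with $\eps$ so small that $\|(4-\Delta_\eps)g\|_{L^1}\le2A$. Below, constants may depend on $A$. We have $\|\Delta_jg\|_{L^1}\lesssim2^{-2j}$. Also $\|g\|_{L^2}\lesssim1$, because the Green function is square integrable. The first bound gives $\E|\la h,g\ra|\lesssim\|h\|_{-9/8,1}$ for every stationary field $h$. By Lemma \ref{lem:obs},
\[
\big|\E e^{i\la\cO_K,g\ra}-\E e^{i\la\sigma,g\ra/\lambda}\big|\lesssim K^{-1/8}+N^{-1/4}.
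\]
The variable $\la\sigma,g\ra/\lambda$ is a normalized sum of $N$ independent, identically distributed, centered variables. Their variance is
\[
\frac2{\lambda^2}\int\la g,R_t\dot B_tR_tg\ra\,dt=\frac2{\lambda^2}\la g,(\lambda-R_1)g\ra=2\la g,B(1+\lambda B)^{-1}g\ra\lesssim1 .
\]
Their third moments are bounded by hypercontractivity. So the characteristic function of $\la\sigma,g\ra/\lambda$ differs from the Gaussian one by $\lesssim N^{-1/2}$. The symbol of the lattice operator $B$ converges to the continuum symbol, by dominated convergence. Letting $\eps\to0$ and then $K\to\infty$ gives \eqref{clt}.
\end{proof}

\appendix
\section{Besov estimates}\label{app}

The following estimates are standard. We include the short proofs because our norms contain an expectation, and because the constants must not depend on the lattice or on the dimension of the target space.

\begin{lemma}\label{lem:besov}
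Let $\bullet$ be a bilinear map with $|f\bullet g|\le|f||g|$. Let $1/p=1/p_1+1/p_2=1/p_3+1/p_4\le1$, let $p'$ be the conjugate exponent of $p$, and let $0<\alpha<\beta$ and $t\ge1$.
\begin{enumerate}
\item[(i)] $\|S_tf\|_p\lesssim t^\alpha\|f\|_{-\alpha,p}$ and $\|(1-S_t)f\|_p\lesssim t^{-\alpha}\|f\|_{\alpha,p}$. If $\alpha<1$, then $\|f(\cdot+y)-f\|_p\lesssim|y|^\alpha\|f\|_{\alpha,p}$.
\item[(ii)] $|(f,g)|\lesssim\|f\|_{-\alpha,p}\|g\|_{\beta,p'}$.
\item[(iii)] $\|f\bullet g\|_{\alpha,p}\lesssim\|f\|_{\alpha,p_1}\|g\|_{p_2}+\|f\|_{p_3}\|g\|_{\alpha,p_4}$.
\item[(iv)] $\|f\bullet g\|_{-\alpha,p}\lesssim\|f\|_{-\alpha,p_1}\|g\|_{\beta,p_2}$.
\item[(v)] If $f$ has frequencies at least $t$, $g$ has frequencies at most $t/2$, and $\alpha\ge\frac12$, then
\[
\|f\bullet g\|_{-\alpha,p}\lesssim t^{1/2-\alpha}\|f\|_{-1/2,p_1}\|g\|_{p_2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The blocks $\Delta_j$ sum to the identity. Each is supported on frequencies in $[2^j,2^{j+2}]$ and is bounded in $\|\cdot\|_p$. Translating its kernel by $y$ changes the kernel by $\lesssim2^j|y|$ in $L^1$. Summing over blocks gives (i) and (ii).

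For (iii), note that $\Delta_j(S_{2^{j-3}}f\bullet S_{2^{j-3}}g)=0$, and apply (i) to the remaining terms.

For (iv), write $\Delta_j(f\bullet g)=\sum_i\Delta_j(\Delta_if\bullet g)$. The terms with $i\le j+3$ contribute $\lesssim2^{j\alpha}$ times the two norms. For $i>j+3$ we may replace $g$ by $(1-S_{2^{i-2}})g$. The $i$-th term is then $\lesssim2^{i(\alpha-\beta)}$ times the two norms, which is summable.

In (v), the field $\Delta_if\bullet g$ vanishes unless $2^i\gtrsim t$, and its frequencies are comparable to $2^i$. H\"older's inequality finishes the proof.
\end{proof}

\begin{thebibliography}{SSZZ22}

\bibitem[BG20]{BG} N. Barashkov and M. Gubinelli, A variational method for $\Phi^4_3$, \emph{Duke Math. J.} 169 (2020), 3339--3415.

\bibitem[BD98]{BD} M. Bou\'e and P. Dupuis, A variational representation for certain functionals of Brownian motion, \emph{Ann. Probab.} 26 (1998), 1641--1659.

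\bibitem[CJP74]{CJP} S. Coleman, R. Jackiw and H. D. Politzer, Spontaneous symmetry breaking in the $O(N)$ model for large $N$, \emph{Phys. Rev. D} 10 (1974), 2491--2499.

\bibitem[Cru83]{Cru} A. B. Cruzeiro, \'Equations diff\'erentielles sur l'espace de Wiener et formules de Cameron--Martin non-lin\'eaires, \emph{J. Funct. Anal.} 54 (1983), 206--227.

\bibitem[DS26]{DS} M. G. Delgadino and S. A. Smith, Mass generation for the two dimensional $O(N)$ linear sigma model in the large $N$ limit, arXiv:2601.19630.

\bibitem[DF87]{DF} P. Diaconis and D. Freedman, A dozen de Finetti-style results in search of a theory, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23 (1987), 397--423.

\bibitem[GH21]{GH} M. Gubinelli and M. Hofmanov\'a, A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory, \emph{Comm. Math. Phys.} 384 (2021), 1--75.

\bibitem[HM18]{HM} M. Hairer and K. Matetski, Discretisations of rough stochastic PDEs, \emph{Ann. Probab.} 46 (2018), 1651--1709.

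\bibitem[JHL26]{JHL} W. Jiang, P. Hou and Z. Li, Quantitative Gaussian limits of periodic $O(N)$ models at and below the critical temperature, arXiv:2611.14570.

\bibitem[Kup80]{Kup} A. Kupiainen, $1/n$ expansion for a quantum field model, \emph{Comm. Math. Phys.} 74 (1980), 199--222.

\bibitem[Lac22]{Lac} D. Lacker, Quantitative approximate independence for continuous mean field Gibbs measures, \emph{Electron. J. Probab.} 27 (2022); arXiv:2105.03238.

\bibitem[Leh13]{Leh} J. Lehec, Representation formula for the entropy and functional inequalities, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49 (2013), 885--899.

\bibitem[Nua06]{Nua} D. Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.

\bibitem[RW24]{RW} Z. Ren and S. Wang, Size of chaos for Gibbs measures of mean field interacting diffusions, arXiv:2411.14236.

\bibitem[SSZZ22]{SSZZ} H. Shen, S. A. Smith, R. Zhu and X. Zhu, Large $N$ limit of the $O(N)$ linear sigma model via stochastic quantization, \emph{Ann. Probab.} 50 (2022), 131--202.

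\bibitem[SZZ22]{SZZ} H. Shen, R. Zhu and X. Zhu, Large $N$ limit of the $O(N)$ linear sigma model in 3D, \emph{Comm. Math. Phys.} 394 (2022); arXiv:2102.02628.

\bibitem[SZZ23]{SZZ2} H. Shen, R. Zhu and X. Zhu, Large $N$ limit and $1/N$ expansion of invariant observables in $O(N)$ linear $\sigma$-model via SPDE, arXiv:2306.05166.

\bibitem[Wil73]{Wil} K. G. Wilson, Quantum field-theory models in less than 4 dimensions, \emph{Phys. Rev. D} 7 (1973), 2911--2926.

\bibitem[ZZ18]{ZZ} R. Zhu and X. Zhu, Lattice approximation to the dynamical $\Phi^4_3$ model, \emph{Ann. Probab.} 46 (2018), 397--455.

\end{thebibliography}

\end{document}
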